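\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\title{Sharp Subalgebra Bounds and Exponential Projective Dimension for Quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{conjecture}{Conjecture}
\newtheorem{MainTh}{Main Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{keylemma}{Key Lemma}
\newcommand\inc{\subseteq}
\newcommand\pd{\operatorname{pd}}
\newcommand\vect[2]{#1_1,\ldots,#1_{#2}}

\begin{document}
\maketitle

\begin{abstract}
We show that $n$ quadratic forms over any field lie in a subalgebra generated by a regular sequence of at most $2^n$ linear and quadratic forms, and that $2^n$ is optimal for every $n\ge3$. More precisely, we find the optimal bound in terms of the number of quadrics, the number of accompanying linear forms, and the height. We also construct, over every field and for all large $n$, ideals generated by $n$ quadrics whose quotients have projective dimension at least $2^n/n^{19}$. Thus the best Stillman bound for quadrics is $2^n$ up to a polynomial factor. This disproves the quadratic bound conjectured by Ananyan and Hochster.
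\end{abstract}

\section{Introduction}

Let $K$ be a field and let $R=K[\vect xN]$ have the standard grading. We write $\pd$ for projective dimension over $R$. Let $P(n)=P_K(n)$ be the supremum of $\pd(R/I)$ over all $N$ and all ideals $I$ generated by at most $n$ quadratic forms. Stillman \cite{PS} asked whether this number, and its analogue in each degree, is finite.

Ananyan and Hochster \cite{AH1} proved that $P(n)$ is finite by placing the quadrics in a subalgebra generated by a regular sequence, with a bound on its length asymptotic to $2n^{2n}$. They later answered Stillman's question in all degrees \cite{AH2}, and lowered the bound for quadrics, over an algebraically closed field, to $2^{n+1}(n-2)+4$ \cite{AH3}. This has remained the best general bound on $P(n)$; see the table in \cite{GMM}. A far smaller bound was proposed as a question by Huneke, Mantero, McCullough and Seceleanu \cite[\S6]{HMMS1}, and as a conjecture in \cite[Conjecture 11.4]{AH3}.

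\begin{conjecture}\label{conj}
If $I$ is generated by $n$ quadrics and has height $h$, then $\pd(R/I)\le h(n-h+1)$.
\end{conjecture}

McCullough's examples \cite{Mc} attain $h(n-h+1)$. They give $P(n)\ge\lfloor (n+1)^2/4\rfloor$, and we know of no larger lower bound in the literature. Conjecture \ref{conj} holds for $h\le2$ \cite{HMMS1} and for $n\le4$ \cite{HMMS2}. For $h=3$, Greif, Mantero and McCullough \cite{GMM} recently obtained the bound $\max\{3n+1,4n-10\}$.

In this paper we solve the subalgebra problem of \cite{AH1} exactly, over every field. One consequence is a bound on projective dimension that is linear in $n$ for each fixed height, although for $h\le3$ the results just quoted are sharper. We then show that Conjecture \ref{conj} is false, and that $P(n)^{1/n}$ tends to $2$. We do not determine $P(n)$ exactly.

\section{The main results}

For integers $m\ge0$ and $0\le h<n$, put
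$$B(m,n,h)=\max_{0\le j\le h}b_j,\qquad b_j=2^{h-j}(m+j)(n-h+j+1).$$
The $b_j$ decrease from $j=2$ on, so only $j\le2$ matters. In particular,
$$B(0,n,1)=n+1,\qquad B(0,n,h)=2^{h-1}(n-h+3)\quad\hbox{for }h\ge2.$$

\begin{MainTh}
Let $K$ be any field. Let $L\inc R_1$ have dimension $m$, let $\vect Fn$ be linearly independent quadratic forms, and let $h$ be the height of the ideal they generate in $R/LR$. Assume $h<n$. Then there are linear forms $\vect yb$, and quadrics $\vect Gc$ chosen among the $F_i$, such that
\begin{enumerate}[(1)]
\item $\vect yb,\vect Gc$ is a regular sequence;
\item $K[\vect yb,\vect Gc]$ contains $L$ and all the $F_i$;
\item $c\le h$ and $b+c\le B(m,n,h)$.
\end{enumerate}
Conversely, for every $K$ and every $(m,n,h)$ with $h<n$ and $(m,h)\ne(0,0)$, there are such $L,\vect Fn$ that lie in no subalgebra generated by a regular sequence of fewer than $B(m,n,h)$ forms.
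\end{MainTh}

When $h=n$, a basis of $L$ and the $F_i$ are themselves a regular sequence. To draw consequences, put $k=n-h+j$, so that $b_j\le 2^{n-k}(m+k-1)(k+1)$. The product $(m+k-1)(k+1)$ is at most $(m+k)^2-1\le2^{m+k}$. It is at most $m2^k$ when $m\ge3$, since $k^2-1\le3\binom k2\le3(2^k-k-1)$. As $B$ is nondecreasing in $m$, we get
\begin{equation}\label{est}
B(m,n,h)\le2^{m+n},\qquad B(m,n,h)\le\max(m,3)\,2^n.
\end{equation}

Thus {\it any $s$ forms of degree at most $2$ lie in a subalgebra generated by a regular sequence of at most $2^s$ linear and quadratic forms}. This is optimal for $s\ge3$, because $B(0,s,s-1)=2^s$.

Let $I=LR+(\vect Fn)$. Killing $L$ and applying Lemma \ref{reg}(c) below gives
$$\pd(R/I)\le m+2^{h-1}(n-h+3),\qquad \pd(R/I)\le m+2^n.$$
By homogenizing and localizing, one also gets $\pd(R/I)\le2^s$ for every ideal $I$ generated by $s$ polynomials of degree at most $2$.

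\begin{MainTh}
For every field $K$ and all sufficiently large $n$ (depending only on the characteristic),
$$2^n/n^{19}\ \le\ P_K(n)\ \le\ 2^n.$$
\end{MainTh}

\noindent{\bf Example.} Conjecture \ref{conj} already fails for twelve quadrics. Let $u,x,z,w^{(1)},w^{(2)},w^{(3)}$ be vectors of four variables each, and let
$$I=\bigl(u_1^2,\ldots,u_4^2,\ x_1^2,\ldots,x_4^2,\ u\cdot(z-x),\ z\cdot w^{(1)},\ z\cdot w^{(2)},\ z\cdot w^{(3)}\bigr).$$
The last three generators are a regular sequence modulo $(u,x)$. So $h=11$, and the conjectured bound is $22$. Put $\sigma=\prod_i u_ix_i$. Substituting $z=x$ and $w^{(l)}=0$ shows that $\sigma\notin I$. Modulo $I$, the product $u_1u_2u_3u_4$ kills every $z_i-x_i$. Hence $\sigma$ kills the $u_i,x_i,z_i$, and $\sigma w^{(l)}_i\equiv(\sigma/x_i)\,z\cdot w^{(l)}\equiv0$. Therefore $R/I$ has depth zero, and $\pd(R/I)=24$.

\section{Preliminary results}

The following facts are standard; see \cite[\S3]{AH1}. All forms in regular sequences have positive degree.

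\begin{lemma}\label{reg}
Let $U\inc R_1$ be a subspace.
\begin{enumerate}[(a)]
\item A sequence of forms that is regular modulo $UR$ is regular modulo $U'R$ for every $U'\inc U$.
\item A regular sequence of forms in $K[U]$, followed by a sequence of forms that is regular modulo $UR$, is regular in $R$.
\item If the generators of $I$ lie in the subalgebra generated by a regular sequence of $t$ forms, then $\pd(R/I)\le t$. \qed
\end{enumerate}
\end{lemma}

Call a space of quadrics {\it regular} if one, and hence every, basis is a regular sequence. Fix $L\inc R_1$ and $V\inc R_2$. For $L\inc U\inc R_1$ write $V_U=V\cap UR$. We call $U$ {\it admissible} for $(L,V)$ if $V_U\inc K[U]$ and the image of $V$ in $R/UR$ is regular. Its {\it size} is $\dim U+\dim V/V_U$.

If $U$ is admissible, a basis of $U$ and any lift of a basis of $V/V_U$ form a regular sequence whose algebra contains $L$ and $V$. Conversely, suppose $L$ and $V$ lie in the algebra generated by a regular sequence of $t$ forms. Then the span $U$ of its linear members is admissible of size at most $t$, because the degree $2$ part of the algebra is spanned by $K[U]_2$ and the quadratic members.

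\begin{lemma}\label{min}
There is a unique smallest admissible subspace, and it has the least size.
\end{lemma}

\begin{proof}
The space $R_1$ is admissible. Let $U_1,U_2$ be admissible and let $U=U_1\cap U_2$. Then $V_U\inc K[U_1]\cap K[U_2]=K[U]$. To check that the image of $V$ modulo $U$ is regular, pass to $R/UR$ and assume $U=0$. Now $V_{U_1}\cap V_{U_2}=0$, so $V_{U_1}$ embeds in the image of $V$ modulo $U_2$. It is therefore regular by Lemma \ref{reg}(a), and $V$ is regular by Lemma \ref{reg}(b). Thus $U$ is admissible.

If $U'\inc U$ are both admissible, then $V_U/V_{U'}$ is a regular space of quadrics in $K[U/U']$. Its dimension is at most $\dim U/U'$, so the size of $U'$ is at most that of $U$.
\end{proof}

\begin{lemma}\label{descent}
The least size of an admissible subspace does not change when $K$ is replaced by its algebraic closure $\overline K$.
\end{lemma}

\begin{proof}
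Admissibility of a subspace defined over $K$ is unaffected by the extension. So we extend scalars to $\overline K$ and show that the smallest admissible subspace $U$ is defined over $K$.

Let $U'\inc U$ be spanned by $L$ and the first partial derivatives of the elements of $V_U$. Each $f\in V_U$ lies in $\overline K[U']$, except that in characteristic $2$ we may have to add the square of a linear form from a fixed complement of $U'$. Hence $V_{U'}\inc\overline K[U']$. Moreover, the image of $V_U$ modulo $U'$ is spanned by squares of independent linear forms, and so is regular. By Lemma \ref{reg}(b), $U'$ is admissible. Thus $U'=U$.

Let $K'$ be generated over $K$ by the coordinates of the reduced echelon basis of $U$. By uniqueness, $U$ is stable under $\operatorname{Aut}(\overline K/K)$, so $K'/K$ is finite and purely inseparable. Work over $K'$, and let a $K$-derivation $D$ of $K'$ act on the coefficients of polynomials. It preserves $L$ and $V$, and it maps $K'[U]_2$ into the ideal generated by $U$. So it preserves $V_U$. It commutes with partial derivatives, so it preserves $U'=U$. Applied to an echelon basis vector, $D$ gives a vector of $U$ whose pivot coordinates vanish, and this vector must be zero. Hence $D=0$. A finite extension with no nonzero derivation is separable, so $K'=K$.
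\end{proof}

The {\it rank} of a quadratic form is the least number of linear forms over $\overline K$ in which it can be written. Having rank at most a given number is a closed condition. In every characteristic, a form of rank $2r$ is equivalent over $\overline K$ to $x_1x_2+\cdots+x_{2r-1}x_{2r}$, whose polar bilinear form is nondegenerate. The next proof adapts the argument of Flanders \cite{Fl} for spaces of matrices of bounded rank.

\begin{lemma}\label{rank}
Let $K$ be algebraically closed. Let $W\inc R_2$ have dimension at most $k$, and let the largest rank of an element of $W$ be $2r$. Then $W\inc K[U]$ for some $U\inc R_1$ with $\dim U\le(k+1)r$.
\end{lemma}

\begin{proof}
We may assume $r\ge1$. Choose $Q\in W$ of rank $2r$ and coordinates $y=(\vect y{2r})$, $z$ with $Q=Q(y)$. Write another element of $W$ as $Q'=a(y)+b(y,z)+c(z)$, with $b$ bilinear. The polar form $\beta_t$ of $Q_t=Q+ta$ is nondegenerate over $K[[t]]$. So $b(y,z)=\beta_t(y,M_tz)$ for a matrix $M_t$ over $K[[t]]$, and
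$$Q+tQ'=Q_t(y+tM_tz)+\bigl(tc(z)-t^2Q_t(M_tz)\bigr).$$
The left side has rank at most $2r$, so the form in parentheses vanishes. Thus $c=0$ and $Q(M_0z)=0$. Since $Q$ vanishes on the image of $M_0$, this matrix has rank at most $r$. So $Q'$ involves at most $r$ linear forms besides $y$. Extending $Q$ to a basis of $W$, we need at most $2r+(k-1)r$ linear forms in all.
\end{proof}

\section{The rank strata and the proof of the first main theorem}

In \cite{AH3}, failure of regularity produces one quadric of small rank, which is then traded for linear forms. We produce a whole family of them, with rank controlled by the dimension of the family, and trade its entire span at once. The method is the classical count of the zeros of a system through the linear combinations of its equations.

\begin{keylemma}
Let $K$ be algebraically closed, and let quadratic forms $\vect Qn$, not necessarily independent, generate an ideal of height $h$. Let $Z_r$ be the set of $\mu\in K^n$ for which $Q_\mu=\sum\mu_iQ_i$ has rank exactly $2r$. Then, for some $r\ge0$,
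$$\dim Z_r\ge n-h+r.$$
\end{keylemma}

\begin{proof}
For fixed $n$ and $N$ this is a first-order statement about algebraically closed fields, since dimension is definable in constructible families. It therefore suffices to treat $K=\overline{\mathbb F}_p$ for all primes $p$.

Let the $Q_i$ be defined over $\mathbb F_q$, and let $X\inc\mathbb A^N$ be their zero set. A form of odd rank has $q^{N-1}$ zeros in $\mathbb F_q^N$, and a form of rank $2r\ge0$ has $q^{N-1}\pm(q-1)q^{N-1-r}$ zeros \cite[\S6.2]{LN}. We count the pairs $(\mu,x)\in\mathbb F_q^n\times\mathbb F_q^N$ with $Q_\mu(x)=0$. Fixing $x$ first gives $q^{N+n-1}+(q-1)q^{n-1}|X(\mathbb F_q)|$. Fixing $\mu$ first and comparing, we obtain
$$|X(\mathbb F_q)|\le q^{N-n}\sum_r q^{-r}|Z_r(\mathbb F_q)|.$$
Let $q$ grow through fields over which the components of $X$ are defined. By the Lang--Weil estimates \cite{LW}, $|X(\mathbb F_q)|\ge(1-o(1))q^{N-h}$ and $|Z_r(\mathbb F_q)|=O(q^{\dim Z_r})$. The result follows by comparing exponents.
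\end{proof}

\begin{proof}[Proof of Main Theorem 1]
Let $V$ be the span of the $F_i$, and let $t$ be the least size of an admissible subspace $U$. We must show that $t\le B(m,n,h)$. We can then choose the $G_i$ among the $F_i$ so as to give a basis of $V/V_U$, and $c\le h$ follows from Lemma \ref{reg}(a).

By Lemma \ref{descent} we may assume that $K$ is algebraically closed. We use induction on $n$. By (\ref{est}) and the induction hypothesis, any $M$ linear forms and $n'<n$ quadrics lie in an algebra generated by a regular sequence of at most $\max(M,3)2^{n'}$ forms.

Put $\nu=n-h\ge1$. Apply the Key Lemma to the images $Q_i$ of the $F_i$ in $R/LR$. Choose an irreducible component $Z$ of $Z_r$ with $\dim Z\ge\nu+r$. Let $k$ be the dimension of the linear span of $Z$, and put $j=k-\nu$. Then $r\le j\le h$ and $n-k=h-j$. After a change of basis of $V$, the first $k$ unit vectors belong to $Z$.

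Suppose that $\vect Qk$ can be written in $a$ linear forms. Each $F_i$ differs from a lift of $Q_i$ by an element of $LR$, which requires at most $m$ further linear forms as coefficients. So $L,\vect Fk$ can be written in $M=m(k+1)+a$ linear forms. Treating the remaining quadrics by induction, we get
\begin{equation}\label{step}
t\le\max(M,3)\,2^{h-j},\qquad\hbox{and }t\le M\hbox{ if }j=h.
\end{equation}

\noindent{\bf Case 1: $\dim Z=k$.} Here $Z$ is dense in its span, so Lemma \ref{rank} allows $a=(k+1)j$. Then $M=(m+j)(\nu+j+1)$, and (\ref{step}) gives $t\le b_j$ if $M\ge3$ or $j=h$. We cannot have $m=j=0$, since that would force $F_1=0$. The only remaining possibility is $m=\nu=1$ and $j=0<h$. In that case $t\le3\cdot2^h=b_1$.

\medskip
\noindent{\bf Case 2: $\dim Z<k$.} Now $r\le j-1$. Also $r\ge1$, because $Z_0$ is a linear space. So $2\le j\le h$. Each of $\vect Qk$ has rank $2r$, and we may take $a=2(j-1)k\ge6$. Therefore
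$$2^{-h}t\le m\,\frac{\nu+j+1}{2^j}+\frac{2(j-1)(\nu+j)}{2^j}\le m\,\frac{\nu+3}4+\frac{\nu+3}2=2^{-h}b_2.$$
Indeed, for $j\ge2$ the first fraction is largest at $j=2$ and the second at $j=3$. This proves the upper bound.

\medskip
\noindent{\bf Sharpness.} Choose $j$ with $b_j=B(m,n,h)>0$, and put $k=n-h+j$. Let $L$ be spanned by $\vect xm$, and let
$$F_i=\sum_{l=1}^{m+j}x_ly_{il}\qquad(1\le i\le k).$$
Rename these $M=(m+j)(k+1)$ variables $\vect zM$. Using further variables, let
$$F_{k+i}=\sum_{l=1}^{2^{i-1}M}z_l\,z_{l+2^{i-1}M}\qquad(1\le i\le h-j).$$
There are $2^{h-j}M=B(m,n,h)$ variables altogether. We show that every admissible $U$ contains all of them.

Let $W$ be the span of $\vect Fk$. The space $U$ is also admissible for $(L,W)$, so it contains the smallest such subspace $U_0$. The group $\mathrm{GL}_k(K)$ acts on the first index of the $y_{il}$. It preserves $L$ and $W$, hence $U_0$, and it acts irreducibly on $W$. Thus $W\cap U_0R$ is $0$ or $W$. If it were $0$, then $\vect Fk$ would be regular modulo $L$. This is impossible, since modulo $L$ they lie in an ideal generated by $j<k$ variables. So $W\inc K[U_0]$, and taking partial derivatives gives $\vect zM\in U$. It follows that $F_{k+1}\in V_U\inc K[U]$, so $\vect z{2M}\in U$. Continuing in this way, we find that $U$ contains every variable.

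Finally, let $h'$ be the height of $(\vect Fn)$ modulo $L$. Clearly $h'\le j+(h-j)=h$. Every nonzero $b_j$ is strictly increasing in $h$ for fixed $m,n$. So $h'<h$ would contradict the upper bound already proved.
\end{proof}

\section{The basic step: doubling the number of variables}

For variables $z=(\vect zr)$, let $E(z)$ be the injective hull of $K[z]/(z)$. It has a basis $\delta_\alpha$, $\alpha\in\mathbb N^r$, on which $z_l$ acts by lowering $\alpha_l$ by one, giving zero if $\alpha_l=0$. Let $E_d(z)$ be the span of the $\delta_\alpha$ with $|\alpha|\le d$, which is the annihilator of $(z)^{d+1}$. We say that a $K[z]$-algebra {\it contains} $E_d(z)$ if it has a submodule isomorphic to $E_d(z)$. A homomorphism out of $E_d(z)$ is injective as soon as it does not kill $\delta_0$.

The following lemma isolates the mechanism behind McCullough's examples \cite{Mc}.

\begin{lemma}\label{force}
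Let the $K[z]$-algebra $A$ contain $E_1(z)$. Let $S$ be a $K$-algebra, let $f^{(1)},\ldots,f^{(s)}\in S^r$, and let $J\inc S$ be generated by all their entries. Then $S/J$ is an $S$-module direct summand of
$$(A\otimes_KS)/(z\cdot f^{(1)},\ldots,z\cdot f^{(s)}).$$
\end{lemma}

\begin{proof}
There are $v\ne0$ and $\vect vr$ in $A$ with $z_iv_i=v$ and $z_lv_i=0$ for $l\ne i$. Since $v_i(z\cdot f^{(j)})=vf^{(j)}_i$, the assignment $1\mapsto v\otimes1$ defines a map from $S/J$ to the displayed ring. Choose a $K$-linear map $\lambda:A\to K$ with $\lambda(v)=1$. Then $\lambda\otimes1$ induces a left inverse.
\end{proof}

Our aim is to contain $E_1(z)$ for very many variables while using few quadrics. The next two lemmas double the number of variables at the cost of lowering the order $d$. In positive characteristic the Frobenius map does this directly.

\begin{lemma}\label{charp}
Let $K$ have characteristic $p$, let $e$ be a power of $p$, and let $w=(\vect wr)$ be new variables. If the $K[z]$-algebra $A$ has a submodule isomorphic to $K[z]/(z_1^{pe},\ldots,z_r^{pe})$, then $A'=A[w]/((z\cdot w)^e)$ has a $K[z,w]$-submodule isomorphic to $K[z,w]/(z_i^e,w_i^e:1\le i\le r)$.
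\end{lemma}

\begin{proof}
Let $v$ generate the given submodule, and put $\sigma=\prod_iz_i^{(p-1)e}$. Every $z_i^e$ kills $\sigma v$. Since $(z\cdot w)^e=\sum_l z_l^ew_l^e$, we also have $w_i^e\sigma v=(\sigma/z_i^e)(z\cdot w)^ev=0$ in $A'$. So $1\mapsto\sigma v$ defines a homomorphism. It sends the socle generator to $\prod_i z_i^{pe-1}w_i^{e-1}\cdot v$, which is nonzero even in the quotient $A[w]/(w_1^e,\ldots,w_r^e)$ of $A'$.
\end{proof}

In characteristic zero we use four auxiliary variables.

\begin{lemma}\label{char0}
Let $K$ have characteristic $0$, and let $\langle\ ,\ \rangle$ be a nondegenerate symmetric bilinear form on $K^r$. Let $w=(\vect wr)$, $x=(x_1,x_2)$ and $y=(y_1,y_2)$ be new variables. If $A$ contains $E_{2d+1}(z)$, then
$$A'=A[w,x,y]\big/\bigl(\langle z,z\rangle-x\cdot x,\ \ \langle z,w\rangle-x\cdot y,\ \ y_1^{2d+2},\ y_2^{2d+2}\bigr)$$
contains $E_d(z,w)$.
\end{lemma}

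\begin{proof}
As a $K[z,w]$-module, $A'\otimes_K\overline K$ is a direct sum of copies of $A'$. A map into it that does not kill $\delta_0$ has a component with the same property. So we may assume that $K$ is algebraically closed and, after a change of coordinates, that $\langle z,w\rangle=z\cdot w$.

Let $\Gamma=K[x,Y_1,Y_2]$, with $y_i$ acting as $\partial/\partial Y_i$. We identify $K[x,y]/(y_1^{2d+2},y_2^{2d+2})$ with the submodule of $\Gamma$ generated by $(Y_1Y_2)^{2d+1}$. This contains the submodule $\Gamma'$ of polynomials of degree at most $2d+1$ in $Y$. Put
$$X=E_{2d+1}(z)[w]\otimes_K\Gamma',\qquad X_0=(z\cdot z-x\cdot x,\ z\cdot w-x\cdot y)X.$$
The hypothesis gives a $K[z,w]$-linear map $X/X_0\to A'$. We show that this map does not kill $\delta_0\otimes1$. We then construct a homomorphism $E_d(z,w)\to X/X_0$ sending $\delta_0$ to $\delta_0\otimes1$.

\medskip
\noindent{\bf Step 1: nonvanishing.} The orthogonal group $\mathrm O(2)$ acts on the vectors $x$ and $Y$. By classical invariant theory \cite{We}, its invariants in $\Gamma$ form a polynomial ring on $x\cdot x$, $x\cdot Y$, $Y\cdot Y$. Let $W=(\vect Wr)$ be variables, with $w_i$ acting as $\partial/\partial W_i$. Define $\pi:\Gamma\to K[z,W]$ to be the Reynolds operator followed by the substitution
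$$x\cdot x\mapsto z\cdot z,\qquad x\cdot Y\mapsto z\cdot W,\qquad Y\cdot Y\mapsto W\cdot W.$$
The operators $x\cdot x$ and $x\cdot y$ commute with the Reynolds operator. The second is the derivation with $Y\cdot Y\mapsto2x\cdot Y$, $x\cdot Y\mapsto x\cdot x$ and $x\cdot x\mapsto0$, and $z\cdot w$ acts in the same way on the images. So $\pi$ intertwines $x\cdot x$ with $z\cdot z$, and $x\cdot y$ with $z\cdot w$. Consequently $aw^\beta\otimes\gamma\mapsto a\,w^\beta\pi(\gamma)$, for $a\in A$, defines a map $A'\to A[W]$. It takes $\delta_0\otimes1$ to $\delta_0\ne0$.

\medskip
\noindent{\bf Step 2: a vanishing statement.} Let $\xi$ and $s$ be vectors of $r$ formal variables, and let $\rho,\tau$ be two more formal variables. Put $\delta(\xi)=\sum_\alpha\delta_\alpha\xi^\alpha$ and $\theta=\exp(\rho\,Y\cdot Y/2)$. Then $z_l\delta(\xi)=\xi_l\delta(\xi)$. Since $\exp(\tau\,x\cdot y)$ translates $Y$ by $\tau x$,
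\begin{equation}\label{gauss}
\exp(\tau\,x\cdot y-\rho\tau^2x\cdot x/2)\,\theta=\exp(\rho\tau\,x\cdot Y)\,\theta.
\end{equation}
Consider the following series, with coefficients in $E(z)[w]\otimes_K\Gamma$:
$$G(\xi,s)=\exp(s\cdot w-\rho\,s\cdot s/2)\,\delta(\xi)\otimes\theta=\sum_{a,b,i}G_{a,b,i}\,\rho^i.$$
Here $G_{a,b,i}$ is homogeneous of degree $a$ in $\xi$ and $b$ in $s$, and is zero if an index is negative. We claim that, coefficient by coefficient,
\begin{equation}\label{van}
G_{a,b,i}\equiv0\pmod{X_0}\qquad\hbox{if }a\le d,\ i\le d\hbox{ and }b>a+i.
\end{equation}
To see this, write
\begin{align*}
G(\xi,s+\tau\xi)={}&\exp(s\cdot w-\rho\,s\cdot s/2-\rho\tau\,\xi\cdot s)\\
&\times\exp(\tau\,z\cdot w-\rho\tau^2z\cdot z/2)\,\delta(\xi)\otimes\theta.
\end{align*}
Take the coefficient of $\tau^{i+1}\rho^i$, in bidegree $(a+i+1,\,b-i-1)$. On the left it is $D^{i+1}G_{a,b,i}/(i+1)!$, where $D=\sum_l\xi_l\,\partial/\partial s_l$. On the right it involves only those $\delta_\alpha$ with $|\alpha|\le a+i+1\le2d+1$, and only terms of $\theta$ of degree at most $2i\le2d$ in $Y$. So modulo $X_0$ we may replace $z\cdot w$ and $z\cdot z$ by $x\cdot y$ and $x\cdot x$. After this replacement, (\ref{gauss}) shows that $\tau$ occurs only through $\rho\tau$, so the coefficient is zero. Thus $D^{i+1}G_{a,b,i}\equiv0$.

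Now $D$ is the raising operator for the usual action of $\mathfrak{sl}_2$ on forms of degree $a+b$ in $(\xi,s)$, and bidegree $(a,b)$ is the space of weight $a-b$. Hence $D^{b-a}$ is injective on that space, and it remains so after tensoring with $X/X_0$. Since $i+1\le b-a$, this proves (\ref{van}).

\medskip
\noindent{\bf Step 3: the homomorphism.} Write $\partial_l=\partial/\partial s_l$, and put $\Lambda_j=(-\frac12\sum_l\partial_l^2)^j/j!$ and $\Lambda_{-1}=0$. As operators, $\Lambda_js_l=s_l\Lambda_j-\Lambda_{j-1}\partial_l$. For $a+b\le d$ define
$$H_{a,b}=\sum_{j=0}^a\Lambda_jG_{a,\,b+2j,\,b+j}.$$
(This comes from a formal Fourier transform of $G$ in $s$.) It is a polynomial of bidegree $(a,b)$ with coefficients in $X$, and it is zero if $a=-1$ or $b=-1$. The identities $z_lG=\xi_lG$ and $w_lG=(\partial_l+\rho s_l)G$ say that
$$z_lG_{a,b,i}=\xi_lG_{a-1,b,i},\qquad w_lG_{a,b,i}=\partial_lG_{a,b+1,i}+s_lG_{a,b-1,i-1}.$$
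Substitute these into $H_{a,b}$ and use the commutation rule. The terms involving $\partial_l$ telescope, and we obtain
\begin{align*}
z_lH_{a,b}&=\xi_lH_{a-1,b}+\xi_l\Lambda_aG_{a-1,\,b+2a,\,a+b},\\
w_lH_{a,b}&=s_lH_{a,b-1}+\Lambda_a\partial_lG_{a,\,b+2a+1,\,a+b}.
\end{align*}
By (\ref{van}), the last term in each line vanishes modulo $X_0$. So sending $\delta_{(\alpha,\beta)}$ to the coefficient of $\xi^\alpha s^\beta$ in $H_{|\alpha|,|\beta|}$ defines a $K[z,w]$-linear map $E_d(z,w)\to X/X_0$. It sends $\delta_0$ to $H_{0,0}=\delta_0\otimes1$, as required.
\end{proof}

\section{Size estimates and the proof of the second main theorem}

In this section an {\it equation} is a polynomial of degree at most $2$. It is {\it simple} if it has the form $\ell\ell'-\ell''$ with $\ell,\ell',\ell''$ of degree at most $1$. Let $T(k)$ be the least number of equations that define a quotient of a polynomial ring containing $E_1(z)$, where $z$ consists of $2^k$ of the variables. The equations $z_i^2$ show that $T(k)\le2^k$.

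\begin{lemma}\label{pd}
$P(T(k)+1)\ge2^k$.
\end{lemma}

\begin{proof}
Take an algebra realizing $T(k)$, and adjoin $2^k$ variables $w$ and the equation $z\cdot w$. Write the result as $R/I$. By Lemma \ref{force}, it has a nonzero element killed by all the $w_i$. So $I$ has an associated prime of height at least $2^k$. Homogenize each equation to degree $2$ with a new variable $x_0$. Inverting $x_0$ in the resulting quotient gives $(R/I)[x_0,x_0^{-1}]$. Hence the new ideal also has an associated prime of height at least $2^k$. By the Auslander--Buchsbaum formula at that prime, its quotient has projective dimension at least $2^k$.
\end{proof}

Each doubling step needs one equation of large rank and a number of simple ones. The simple ones can be imposed at logarithmic cost.

\begin{lemma}\label{compress}
Let $S$ be a polynomial ring over $K$, and let $J\inc S$ be generated by at most $2^g$ simple equations, where $g\ge1$. Then $S/J$ is an $S$-module direct summand of $R/I$, where $R$ is obtained from $S$ by adjoining variables and $I$ is generated by $T(g)+8g+1$ equations.
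\end{lemma}

\begin{proof}
Write the generators as $f_\alpha=\ell_\alpha\ell'_\alpha-\ell''_\alpha$ for $\alpha\in\{0,1\}^g$. Form $S'$ by adjoining to $S$ the variables $\xi_{i,0},\xi_{i,1},u_{i,\alpha},v_{i,\alpha}$ for $1\le i\le g$. Put $u_{0,\alpha}=1$ and $v_{0,\alpha}=\ell_\alpha$. Let $J'\inc S'$ be generated by the entries of the $2g$ vectors
$$(u_{i,\alpha}-\xi_{i,\alpha_i}u_{i-1,\alpha})_\alpha,\qquad(v_{i,\alpha}-\xi_{i,\alpha_i}v_{i-1,\alpha})_\alpha\qquad(1\le i\le g).$$
Then $S'/J'=S[\xi]$. In this ring $u_{g,\alpha}=m_\alpha$ and $v_{g,\alpha}=m_\alpha\ell_\alpha$, where $m_\alpha=\prod_i\xi_{i,\alpha_i}$.

Let $A$ realize $T(g)$, with variables $z=(z_\alpha)$. Let $C$ be the quotient of $A\otimes_KS'$ by the dot products of $z$ with these $2g$ vectors. By Lemma \ref{force}, $S'/J'$ is an $S'$-module summand of $C$. Each dot product has the form $q-\xi_{i,0}q_0-\xi_{i,1}q_1$, with $q,q_0,q_1$ of degree at most $2$. After introducing variables for $q_0$ and $q_1$, we can replace it by three equations. So $C$ is defined by $T(g)+6g$ equations.

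Now kill the $2g+1$ equations $\xi_{i,0}^2$, $\xi_{i,1}^2$ and $\sum_\alpha(v_{g,\alpha}\ell'_\alpha-u_{g,\alpha}\ell''_\alpha)$. They belong to $S'$, so the resulting quotient of $C$ has the summand
$$S[\xi]\Big/\Bigl(\xi_{i,0}^2,\ \xi_{i,1}^2\ (1\le i\le g),\ \ \sum_\alpha m_\alpha f_\alpha\Bigr).$$
Let $\sigma$ be the product of all the $\xi$ variables. Modulo their squares, $m_\beta(\sigma/m_\alpha)$ is $\sigma$ if $\beta=\alpha$ and is zero otherwise. So Lemma \ref{force} applies again, with the $m_\alpha$ in the role of $z$. It shows that $S/J$ is a summand of the displayed ring.
\end{proof}

\begin{proof}[Proof of Main Theorem 2]
The upper bound follows from Main Theorem 1, as noted in \S2. For the lower bound, fix $k\ge1$. We first construct an algebra that contains $E_1$ in $2^k$ variables and is defined by $k$ equations together with $O(k^2)$ simple equations. Implied constants depend only on the characteristic. Note that for a variable $t$, repeated squaring imposes $t^e=0$ by means of $O(\log e)$ new variables and simple equations.

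\medskip
\noindent{\bf Case 1: characteristic $p$.} Start with $K[z_1]/(z_1^{p^{k+1}})$. Apply Lemma \ref{charp} $k$ times, with $e=p^k,p^{k-1},\ldots,p$. The variables $(z,w)$ of one step are the variables $z$ of the next. The final algebra has a submodule $K[z]/(z_i^p:1\le i\le2^k)$, so it contains $E_1(z)$. At each step we impose $(z\cdot w)^e=0$ by one equation $t-z\cdot w$, with $t$ a new variable, and $O(k)$ simple equations for $t^e=0$. The initial relation also takes $O(k)$ simple equations.

\medskip
\noindent{\bf Case 2: characteristic $0$.} Put $d_j=2^{k+1-j}-1$, so that $d_{j-1}=2d_j+1$ and $d_k=1$. Start with $K[z_1]/(z_1^{d_0+1})\cong E_{d_0}(z_1)$ and the form $q_0=z_1^2$. At step $j$, for $1\le j\le k$, apply Lemma \ref{char0} with $d=d_j$, with $\langle z,z\rangle=q_{j-1}$, and with new auxiliary variables $x^{(j)},y^{(j)}$. Then put $q_j=\langle z,w\rangle$, a nondegenerate quadratic form in the $2^j$ variables $(z,w)$.

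We keep the $k$ equations $q_j-x^{(j)}\cdot y^{(j)}$. Modulo these, the relations $q_{j-1}-x^{(j)}\cdot x^{(j)}$ become
$$z_1^2-x^{(1)}\cdot x^{(1)},\qquad x^{(j-1)}\cdot y^{(j-1)}-x^{(j)}\cdot x^{(j)}\quad(2\le j\le k).$$
Each involves at most four products, so with new variables it takes a bounded number of simple equations. The remaining $2k+1$ relations are powers of variables, and each takes $O(k)$ simple equations.

\medskip
In both cases the algebra is $S/(J+J'')$, where $J$ is generated by $O(k^2)$ simple equations and $J''$ by $k$ equations. Apply Lemma \ref{compress} to $J$, with $g=2\log_2k+O(1)$, and then kill $J''$. The resulting ring has $S/(J+J'')$ as an $S$-module summand, so it too contains $E_1$ in $2^k$ variables. Therefore
$$T(k)\le k+T(g)+8g+1.$$
By induction $T(k)=O(k)$, and hence $T(k)\le k+O(\log k)$. Using this last estimate for $T(g)$ gives
$$T(k)\le k+18\log_2k+O(\log\log k).$$
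For large $n$, the integer $k=\lceil n-19\log_2n\rceil$ thus satisfies $T(k)+1\le n$. Lemma \ref{pd} now gives $P(n)\ge2^k\ge2^n/n^{19}$.
\end{proof}

\section{The question of the remaining factor}

We have not optimized the exponent $19$. Some unbounded loss is inherent in our construction, since the nilpotence needed at the start grows with the number of doubling steps. Is $P(n)/2^n$ bounded away from zero? One may also fix the height $h$ and let $n$ grow. The largest projective dimension then lies between $h(n-h+1)$ and $2^{h-1}(n-h+3)$, so it is of linear order in $n$. Our examples do not decide whether its slope must be exponential in $h$.

\end{document}
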